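\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\co{\colon\thinspace}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gr}{graph}
\DeclareMathOperator{\ev}{ev}
\newcommand{\RR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\partial}

\title[Nonlinear homomorphisms and Hofer's metric]{Nonlinear homomorphisms and the isometries of Hofer's metric}
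\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Voronov's pullbacks by thick morphisms are nonlinear maps of function spaces whose derivatives are algebra homomorphisms. He asked whether every map with this property is such a pullback, and the answer is known for formal power series. We treat actual maps. Locally the answer is positive, while a map defined on all smooth functions has to be affine. A global form of this duality must therefore concern curved spaces modelled on functions.

We establish it for the group of Hamiltonian diffeomorphisms of a closed symplectic manifold, in a metric form that assumes no differentiability. Every isometry between connected open sets of two such groups, for Hofer's metric, is a composition of a translation, a conjugation by a symplectic or anti-symplectic diffeomorphism, and possibly the inversion. This determines the full isometry group of Hofer's metric. It also shows that a Hofer ball of arbitrarily small radius, as an abstract metric space, determines the symplectic manifold up to the sign of the form.
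\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Thick morphisms outside the formal setting}
A smooth map can be recovered from the homomorphism that it induces on functions. Voronov~\cite{V1,V2} found a nonlinear extension of this picture. A \emph{thick morphism} from $M_1$ to $M_2$ is a canonical relation between the cotangent bundles, given by a generating function $S(x,q)$. It acts on functions by
\begin{equation}\label{eq.pull}
 \Phi^*[g](x)=g(y)+S(x,q)-y^iq_i\,,\qquad
 q_i=\frac{\p g}{\p y^i}(y)\,,\quad y^i=\frac{\p S}{\p q_i}(x,q)\,.
\end{equation}
The derivative of $\Phi^*$ at each $g$ is an algebra homomorphism. In the introduction to~\cite{V2}, maps with this property are called \emph{nonlinear homomorphisms}, and it is asked whether all of them come from thick morphisms. The question is posed both for formal power series and for actual maps. Khudaverdian~\cite{Kh} settled the formal case.

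For actual maps we show that the answer is positive near any given function (Theorem~\ref{thm.local}). However, a nonlinear homomorphism defined on all functions is an ordinary pullback followed by a shift (Theorem~\ref{thm.affine}). The obstacle is the appearance of caustics: a canonical relation takes graphs of differentials to Lagrangian submanifolds that need not be graphs. A global duality should thus be sought on spaces of Lagrangian submanifolds, for which function spaces are only charts. The most important such space is the group of Hamiltonian diffeomorphisms.

\subsection{A nonlinear Banach--Stone theorem}
Let $(M,\omega)$ be a closed connected symplectic manifold. The norm $\osc F=\max F-\min F$ on Hamiltonians gives rise to Hofer's bi-invariant metric on the group $\Ham(M,\omega)$~\cite{Ho,LM1}. By a version of the Banach--Stone theorem~\cite{GM,Ca}, surjective linear isometries for this norm are algebra homomorphisms, up to a sign and modulo constants. Finding the isometries of Hofer's metric is therefore a metric form of Voronov's question.

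Our main result, Theorem~\ref{thm.main}, solves this problem. Let $T$ be a distance-preserving bijection from a nonempty connected open subset of $\Ham(M,\omega)$ onto an open subset of $\Ham(N,\eta)$, openness being understood in Hofer's metric. Then
\begin{equation*}
 \boxed{\quad T(f)=a\circ\sigma^{-1}\circ f^{\pm1}\circ\sigma\,,\qquad \sigma^*\omega=\pm\eta\,,\quad\vphantom{\int_0^1}}
\end{equation*}
where $\sigma\co N\to M$ is a diffeomorphism, $a\in\Ham(N,\eta)$, and the two signs are independent. We do not assume that $T$ respects the group law, is differentiable, or is even continuous in the $C^0$ or $C^\infty$ topology.

This contrasts with the local flatness of Hofer's metric~\cite{BP,McD}. A small $C^\infty$-neighborhood of the identity is isometric to a $C^\infty$-open set of functions with the norm $\osc$, and such a set has many nonlinear isometries of the form~\eqref{eq.pull}. The theorem tells which of them survive on a Hofer ball.

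\subsection{Idea of the proof}
Suppose that $g$ is $C^\infty$-close to $f$. Then their distance is controlled by the points where the difference of their generating functions has its maximum and minimum. Any diffeomorphism that prolongs the segment between $f$ and $g$ must agree with them at such a point, provided that the extremum is attained only there. This holds however irregular the third diffeomorphism is, and it lets us recognize points of $M$ by distances alone.

Baire's theorem gives an open dense set on which $T$ takes small pieces of charts into charts. There we show that $T$ is, up to sign, a nonlinear homomorphism. Like a thick morphism, it is governed by a correspondence between the ambient symplectic manifolds, here $M\times M$ and $N\times N$. We continue this correspondence across the remaining nowhere dense set. Finally, since it takes graphs of diffeomorphisms to graphs of diffeomorphisms, it has to respect the two product structures.

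\subsection{Plan of the paper}
Section~\ref{sec.hom} describes nonlinear homomorphisms. It provides the model for what follows, but the proof of the main theorem does not rely on it. Section~\ref{sec.hofer} states the main theorem and proves two lemmas on shortening paths. Section~\ref{sec.local} contains the local analysis, and Section~\ref{sec.global} the global one. Two elementary topological lemmas are placed in the appendix.

Let us indicate the closest earlier work. Banyaga~\cite{Ba} proved that the \emph{group} $\Ham(M,\omega)$ determines the symplectic manifold up to a constant factor in the form. Lalonde and Polterovich~\cite{LP} studied the isometries given by conjugation with symplectomorphisms. We know of no earlier description of all isometries, even for the two-sphere. Results of the same type in other geometries are Royden's theorem on Teichm\"uller space~\cite{Ro} and the theorems of Lempert~\cite{Le} and Darvas~\cite{Da} on differentiable isometries of spaces of K\"ahler potentials. For open connected sets in normed spaces the prototype is Mankiewicz's theorem~\cite{Ma}.

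The use of extremum sets in Section~\ref{sec.local} descends from proofs of the Banach--Stone theorem, in particular Holszty\'nski's~\cite{Hol}. The lemmas of Section~\ref{sec.hofer} are in the spirit of the curve shortening of Lalonde and McDuff~\cite{LM2}. The last step of the proof, from a homeomorphism to a diffeomorphism, is a standard argument; see~\cite{Fi}.

\subsection{Terminology and notations}
All manifolds are ordinary (not super), closed, connected and of positive dimension. We put $\cE(M)=C^\infty(M)/\RR$. For $F\in\cE(M)$, the sets where $F$ attains its maximum and its minimum are denoted by $Z^+(F)$ and $Z^-(F)$, and their union by $Z(F)$. They are disjoint if $F\neq0$. Signs are identified with $\pm1$.

We use three elementary facts. First, the condition $\xi\in Z^\pm(F)$ is closed in $(\xi,F)$ for the norm $\osc$. Second, $\osc(F_1+F_2)=\osc F_1+\osc F_2$ if and only if $F_1$ and $F_2$ have a common maximum point and a common minimum point. In that case
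\begin{equation}\label{eq.sum}
 Z^\pm(F_1+F_2)=Z^\pm(F_1)\cap Z^\pm(F_2)\,.
\end{equation}
Third, as $t\to+0$,
\begin{equation}\label{eq.dosc}
 \osc(F+tK)=\osc F+t\Bigl(\max_{Z^+(F)}K-\min_{Z^-(F)}K\Bigr)+o(t)\,.
\end{equation}
A set is \emph{residual} if its complement is a countable union of nowhere dense sets. A continuous surjection $N\to M$ is \emph{irreducible} if no proper closed subset of $N$ is mapped onto $M$.

\section{Nonlinear homomorphisms. Local and global description}\label{sec.hom}

\begin{definition}
Let $\cU\subset C^\infty(M_2)$ be convex and open. A map $\alpha\co\cU\to C^\infty(M_1)$ is a \emph{nonlinear homomorphism} if it has the following two properties. The value $\alpha(g)(x)$ is a smooth function of $(g,x)$ when $g$ runs over any finite-dimensional affine family. For every $g$, the derivative $k\mapsto\p_t|_{t=0}\,\alpha(g+tk)$ is a unital algebra homomorphism.
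\end{definition}

The derivative at $g$ is then the pullback by a smooth map $\varphi_g\co M_1\to M_2$. For every function $k$, the value $k(\varphi_g(x))$ is a derivative of $\alpha$. Hence $\varphi_g(x)$ is also smooth in $(g,x)$ on finite-dimensional affine families.

\begin{lemma}\label{lem.A}
Fix $x\in M_1$ and write $y(g)=\varphi_g(x)$. There is a symmetric linear map $A_g\co T^*_{y(g)}M_2\to T_{y(g)}M_2$ such that
\begin{equation}\label{eq.A}
 \p_t|_{t=0}\,y(g+tk)=A_g\,dk\bigl(y(g)\bigr)
\end{equation}
for all $k$. If $dk(y(g))=0$ and $g+tk\in\cU$, then
\begin{equation*}
 y(g+tk)=y(g)\,,\qquad \alpha(g+tk)(x)=\alpha(g)(x)+t\,k\bigl(y(g)\bigr)\,.
\end{equation*}
\end{lemma}
\begin{proof}
Denote the left-hand side of~\eqref{eq.A} by $v(k)$. The equality of the mixed derivatives of $\alpha(g+tk+uh)(x)$ gives $dh(v(k))=dk(v(h))$ for all $h$ and $k$. So $v(k)$ depends only on $dk(y(g))$, linearly and symmetrically.

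Suppose that $dk(y(g))=0$, and put $y_t=y(g+tk)$. On a compact interval of $t$, equation~\eqref{eq.A} gives
\begin{equation*}
 |\dot y_t|\leq C\,|dk(y_t)|\leq C'\operatorname{dist}(y_t,y_0)\,.
\end{equation*}
By Gronwall's inequality, $y_t=y_0$. It remains to integrate the equation $\p_t\,\alpha(g+tk)(x)=k(y_t)$.
\end{proof}

\begin{theorem}\label{thm.local}
Let $\alpha$ be a nonlinear homomorphism and $g_0\in\cU$. For $g$ near zero, $\alpha(g_0+g)$ is the pullback of $g$ by a thick morphism with smooth generating functions.

More precisely, let $x_0\in M_1$, and let $y^i$ be functions on $M_2$ that form a coordinate system near $\varphi_{g_0}(x_0)$. Put $S(x,q)=\alpha(g_0+y^iq_i)(x)$. For $x$ near $x_0$ and $g$ near zero, the last two equations in~\eqref{eq.pull} have a unique solution with small $q$, and $\alpha(g_0+g)(x)=\Phi^*[g](x)$.
\end{theorem}
\begin{proof}
The derivatives $\p S/\p q_i$ are the coordinates of the point $\varphi_{g_0+y^iq_i}(x)$. If $g$ is small in $C^2$, the map $q\mapsto\frac{\p g}{\p y}\bigl(\frac{\p S}{\p q}(x,q)\bigr)$ is a contraction of a small ball. This gives the solution $(\bar y,\bar q)$.

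The function $k=g-y^i\bar q_i$ has zero differential at $\bar y=\varphi_{g_0+y^i\bar q_i}(x)$. By Lemma~\ref{lem.A},
\begin{equation*}
 \alpha(g_0+g)(x)=S(x,\bar q)+k(\bar y)=g(\bar y)+S(x,\bar q)-\bar y^i\bar q_i\,.\qedhere
\end{equation*}
\end{proof}

The canonical relation defined by $S$ consists of the pairs of covectors $dg(\varphi_{g_0+g}(x))$ and $d\bigl(\alpha(g_0+g)\bigr)(x)$, so it does not depend on the coordinates. Its germ is a symplectic micromorphism in the sense of~\cite{CDW} when $\alpha(g_0)=0$. Recovering $S$ from linear combinations of coordinates is the device used in the formal case in~\cite{V2,Kh}.

\begin{theorem}\label{thm.affine}
A nonlinear homomorphism defined on the whole of $C^\infty(M_2)$ has the form $\alpha(g)=\varphi^*g+\alpha(0)$ for a smooth map $\varphi\co M_1\to M_2$.
\end{theorem}
\begin{proof}
Fix $x$ and $g$, and take coordinates centered at $y(g)$. Let $k$ be a function equal to $\frac12|y|^2$ near this point. By Lemma~\ref{lem.A}, $y(g+tk)=0$ for all real $t$. Put $A(t)=A_{g+tk}$ and $Y(t,u)=y(g+tk+uh)$, where $h$ is arbitrary. By~\eqref{eq.A},
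\begin{equation*}
 \p_tY=A_{g+tk+uh}\,Y\quad\text{for small $u$}\,,\qquad \p_uY(t,0)=A(t)\,dh(0)\,.
\end{equation*}
Differentiating the first equation in $u$ at $u=0$ gives $\dot A=A^2$. Thus $A(t)=A_g(1-tA_g)^{-1}$. This solution exists for all real $t$ only if the symmetric matrix $A_g$ is zero. Hence $\varphi_g$ does not depend on $g$.
\end{proof}

\begin{example}\label{ex.hj}
Choose a Riemannian metric on $M$. Let $\alpha$ be the time-one map of the Hamilton--Jacobi equation $\p_tg=\frac12|dg|^2$, defined for $g$ small in $C^2$. It is a nonlinear homomorphism. It is not affine, and its derivative at zero is the identity.

For two solutions $g_1$ and $g_2$, the critical points of $g_1-g_2$ move along common characteristics, and the critical values stay constant. Therefore $\alpha$ preserves the distance $\osc(g_1-g_2)$. It is an isometry between two $C^\infty$-neighborhoods of zero in $\cE(M)$.
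\end{example}

\section{Hofer's metric: flat charts and shortening of paths}\label{sec.hofer}

From now on $f,g,h$ denote diffeomorphisms. Let $G=\Ham(M,\omega)$ and $G'=\Ham(N,\eta)$. The \emph{length} of a Hamiltonian isotopy generated by $H_t$ is $\int\osc H_t\,dt$. Hofer's distance $d(f,g)$ is the infimum of the lengths of the isotopies from $f$ to $g$.

\begin{theorem}\label{thm.main}
Let $U\subset G$ and $U'\subset G'$ be nonempty sets, open for Hofer's metric, with $U$ connected. Let $T\co U\to U'$ be a bijection that preserves distances. Then there are a diffeomorphism $\sigma\co N\to M$ with $\sigma^*\omega=\pm\eta$, an element $a\in G'$ and a sign $\kappa$ such that
\begin{equation}\label{eq.main}
 Tf=a\,\sigma^{-1}f^{\kappa}\sigma\qquad\text{for all $f\in U$}\,.
\end{equation}
\end{theorem}

Conversely, formula~\eqref{eq.main} always defines an isometry of $G$ onto $G'$. The proof of the theorem is completed in Section~\ref{sec.global}. We first recall the two results of symplectic topology on which it rests.

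Use Weinstein's theorem to identify a neighborhood of the diagonal in $M\times M$ with a neighborhood of the zero section in $T^*M$. If $F\in\cE(M)$ is small in $C^2$, the graph of $dF$ becomes the graph of an element $\Gamma(F)\in G$, and $F$ is called its generating function.

\begin{itemize}
\item[(H1)] (Hofer~\cite{Ho}, Lalonde--McDuff~\cite{LM1}.) The function $d$ is a bi-invariant metric. For every nonempty open $B\subset M$, the distances $d(1,f)$ with $f(B)\cap B=\varnothing$ are bounded away from zero.
\item[(H2)] (Local flatness: Bialy--Polterovich~\cite{BP} for $\RR^{2n}$, McDuff~\cite{McD} for all closed manifolds.) There are $m\geq2$ and $\varepsilon>0$ such that
\begin{equation*}
 d\bigl(\Gamma(F_1),\Gamma(F_2)\bigr)=\osc(F_1-F_2)
\end{equation*}
whenever $\|F_1\|_{C^m}<\varepsilon$ and $\|F_2\|_{C^m}<\varepsilon$.
\end{itemize}

Statement (H2) is often given for $F_2=0$ only. The general case follows by invariance, for a smaller ball. Indeed, up to a common constant, the critical values of $F_1-F_2$ are the actions of the fixed points of $\Gamma(F_2)^{-1}\Gamma(F_1)$.

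The maps $F\mapsto a\,\Gamma(F)$, where $a\in G$ and $\|F\|_{C^m}<\varepsilon$, will be called \emph{flat charts}. They define the smooth topology on $G$. In it, $G$ is a connected topological group, locally homeomorphic to a separable Fr\'echet space. In particular it is a second countable Baire space, and $d$ is continuous. \emph{Unless $d$ is mentioned, topological terms below refer to the smooth topology.} The sets $U$ and $U'$ are open in this topology too. Any two points of $U$ are joined by a smooth path in $U$, because every $d$-ball has this property.

Inside a flat chart we use additive notation. Thus $g-f\in\cE(M)$ is the difference of generating functions, and $f+F$ is obtained by adding $F$ to the generating function of $f$. Each $f$ in the chart determines a diffeomorphism $\pi_f$ of $M$. It sends $\xi$ to the first coordinate of the point of $\gr f$ that lies over $\xi$ in the cotangent bundle.

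Let $\exp(tK)$ denote the Hamiltonian flow of $K$. A smooth path $f_t$ with $f_0=f$ has \emph{velocity} $K$ if it is tangent to $f\exp(tK)$ at $t=0$. With a suitable sign in the Weinstein identification, the Hamilton--Jacobi equation then reads
\begin{equation}\label{eq.hj}
 f_t-f=t\,K\circ\pi_f+o(t)\,.
\end{equation}

\begin{definition}
A pair $(f,g)$ is \emph{close} if $f\neq g$ and both lie in one flat chart. Its sets of \emph{poles} are
\begin{equation*}
 P^\pm(f,g)=\pi_f\bigl(Z^\pm(g-f)\bigr)\subset M\,.
\end{equation*}
\end{definition}

Over a critical point of $g-f$ the two graphs meet. Therefore $f=g$ at every pole, and $P^\pm(g,f)=P^\mp(f,g)$. If $g_t$ starts at $g$ with velocity $K$, then (H2), \eqref{eq.dosc} and~\eqref{eq.hj} give, as $t\to+0$,
\begin{equation}\label{eq.var}
 d(f,g_t)=d(f,g)+t\Bigl(\max_{P^+(f,g)}K-\min_{P^-(f,g)}K\Bigr)+o(t)\,.
\end{equation}
This formula shows that the poles do not depend on the chart.

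In the next two lemmas, only the pairs declared to be close have to lie in charts.

\begin{lemma}\label{lem.four}
Let $(p,q)$ and $(p',q')$ be close pairs such that
\begin{equation*}
 d(p,q')=d(p,q)+d(q,p')+d(p',q')\,.
\end{equation*}
Then $P^+(p,q)$ meets $P^+(p',q')$, and $P^-(p,q)$ meets $P^-(p',q')$.
\end{lemma}
\begin{proof}
Suppose that the first two sets are disjoint. Choose $K\geq0$ equal to $1$ on $P^+(p',q')$ and to $0$ on $P^+(p,q)\cup P^-(p',q')$. By~\eqref{eq.var},
\begin{align*}
 d\bigl(p,q\exp(tK)\bigr)&\leq d(p,q)+o(t)\,,\\
 d\bigl(p'\exp(tK),q'\bigr)&=d(p',q')-t+o(t)\,.
\end{align*}
The distance between $q\exp(tK)$ and $p'\exp(tK)$ equals $d(q,p')$. For small $t$ this contradicts the triangle inequality. The second assertion follows by reversing the order of the four points.
\end{proof}

\begin{lemma}\label{lem.three}
Let $(q,r)$ be a close pair such that one of the sets $P^\pm(q,r)$ is a single point $x$. If $p\in G$ satisfies $d(p,r)=d(p,q)+d(q,r)$, then $p(x)=q(x)$.
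\end{lemma}
\begin{proof}
Let $P^+(q,r)=\{x\}$. Put $u=q^{-1}p$ and suppose that $u(x)\neq x$. Choose $L\geq0$ with $L(x)=1$, vanishing at $u^{-1}(x)$ and on $P^-(q,r)$. Consider the path
\begin{equation*}
 q_t=q\,u\exp(-tL)\,u^{-1}\exp(tL)\,.
\end{equation*}
The element $p^{-1}q_t$ is conjugate to $p^{-1}q$, so $d(p,q_t)=d(p,q)$.

The velocity of the path is $K=L-L\circ u^{-1}$. We have $K(x)=1$, and $K\leq0$ on $P^-(q,r)$. Formula~\eqref{eq.var} for the pair $(r,q)$ gives $d(r,q_t)\leq d(r,q)-t+o(t)$. This contradicts the triangle inequality. If $P^-(q,r)=\{x\}$, choose $L$ vanishing on $P^+(q,r)$ instead and reverse its sign.
\end{proof}

\section{Isometries as nonlinear homomorphisms}\label{sec.local}

Let $T\co U\to U'$ be as in Theorem~\ref{thm.main}. We call $f\in U$ \emph{regular} if $T$ maps some neighborhood of $f$ into a flat chart of $G'$. Let $\cR$ be the set of regular elements.

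\begin{lemma}\label{lem.regular}
The set $\cR$ is open and dense in $U$. On $\cR$, the diffeomorphisms $Tf$ and $(Tf)^{-1}$ depend continuously on $f$ in the $C^0$ topology.
\end{lemma}
\begin{proof}
Take $m$ and $\varepsilon$ from (H2) for $N$. Let $\mathcal B\subset G'$ consist of the elements $\Gamma(F)$ with $\|F\|_{C^{m+1}}<\varepsilon/2$. We claim that the $d$-closure $\overline{\mathcal B}$ lies in the flat chart centered at $1$.

Let $\Gamma(F_n)\in\mathcal B$ tend to $g\in G'$ in the metric $d$. After passing to a subsequence, $F_n\to F$ in $C^m$, where $\|F\|_{C^m}\leq\varepsilon/2$. Then $\Gamma(F_n)$ converges uniformly to the map whose graph is the graph of $dF$. If this map differed from $g$, the elements $g^{-1}\Gamma(F_n)$ would displace a fixed ball for all large $n$, contrary to (H1). So the graph of the $C^1$ section $dF$ is a smooth submanifold. Hence $F$ is smooth and $g=\Gamma(F)$, as claimed.

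Countably many left translates of $\overline{\mathcal B}$ cover $G'$. Their preimages under $T$ are $d$-closed in $U$, hence closed. By Baire's theorem, the union of their interiors is dense in $U$. This union is contained in the open set $\cR$.

Near a regular element, the generating function of $Tf$ is bounded in $C^2$ and depends continuously on $f$ in the norm $\osc$. By the Arzel\`a--Ascoli theorem it is continuous in $C^1$. This proves the last assertion.
\end{proof}

Let $\cV\subset U$ be a nonempty convex open subset of a flat chart which $T$ maps into a flat chart. Every regular element lies in such a set. When $f\in\cV$ is fixed, we write
\begin{equation*}
 \tilde F=T(f+F)-Tf\in\cE(N)\qquad\text{for $F\in\cV-f$}\,.
\end{equation*}
Then $\tilde0=0$ and $\osc(\tilde F_1-\tilde F_2)=\osc(F_1-F_2)$. The next lemma is the only place where we use that the image of $T$ is open.

\begin{lemma}\label{lem.test}
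Fix $f\in\cV$. Let $\cO$ be an open subset of $(\cV-f)\setminus\{0\}$. Assume that every point of $M$ is the only maximum point, or the only minimum point, of some $F\in\cO$. Then there is a compact set $\cF\subset\cO$ with the following property. If $\beta\in\cE(N)$ is sufficiently small and
\begin{equation}\label{eq.test}
 \osc(\tilde F-\beta)=\osc\tilde F\qquad\text{for all $F\in\cF$}\,,
\end{equation}
then $\beta=0$.
\end{lemma}
\begin{proof}
We can move the extremum of a function over a neighborhood of a point by composing the function with diffeomorphisms close to the identity. Since $M$ is compact, we obtain a compact set $\cF\subset\cO$ such that, for every $\xi\in M$, it contains two functions $F$ and $\lambda F$, $\lambda>1$, with $\xi$ as the only maximum or the only minimum.

For small $\beta$, the element $Tf+\beta$ lies in $U'$, so it equals $Tb$ for some $b\in U$. By~\eqref{eq.test}, $d(b,f+F)=\osc F$ and $d(b,f+\lambda F)=\lambda\osc F$. Thus
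\begin{equation*}
 d(b,f+\lambda F)=d(b,f+F)+d(f+F,f+\lambda F)\,.
\end{equation*}
By Lemma~\ref{lem.three}, $b$ agrees with $f+F$ at $\pi_f(\xi)$, and $f+F$ agrees there with $f$. As $\xi$ is arbitrary, $b=f$ and $\beta=0$.
\end{proof}

\begin{theorem}\label{thm.stone}
There are a sign $s$ and irreducible surjections $\rho_f\co N\to M$, $f\in\cV$, such that $\rho_f(y)$ is continuous in $(f,y)$ and
\begin{equation}\label{eq.stone}
 Z^\pm(Tg-Tf)=\rho_f^{-1}\bigl(Z^{\pm s}(g-f)\bigr)
\end{equation}
for all distinct $f,g\in\cV$. The derivative of $T$ at $f$, taken pointwise on $N$ and modulo constants, exists and equals $K\mapsto s\,K\circ\rho_f$.
\end{theorem}
\begin{proof}
Call a triple $(f,y,\xi)\in\cV\times N\times M$ \emph{linked} if $\xi\in Z(F)$ implies $y\in Z(\tilde F)$ for all nonzero $F\in\cV-f$.

\emph{Step 1: every pair $(f,y)$ is linked to some $\xi$.}
Suppose not. Let $\cO$ be the open set of nonzero $F$ with $y\notin Z(\tilde F)$. Every point of $M$ is an extremum point of some $F\in\cO$. After a small change of $F$, it is the only maximum or the only minimum. Let $\cF$ be given by Lemma~\ref{lem.test}. By compactness, there are a neighborhood $B$ of $y$ and $\delta>0$ such that
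\begin{equation*}
 \min\tilde F+\delta\leq\tilde F\leq\max\tilde F-\delta\quad\text{on $B$, for all $F\in\cF$}\,.
\end{equation*}
A small nonzero bump function $\beta$ supported in $B$ then satisfies~\eqref{eq.test}. This is a contradiction.

\emph{Step 2: the signs.}
Let $(f,y,\xi)$ be linked. The nonzero $F\in\cV-f$ with $\xi\in Z^+(F)$ form a convex set. It is covered by the two disjoint closed conditions $y\in Z^+(\tilde F)$ and $y\in Z^-(\tilde F)$, so only one of them occurs. The same applies to $Z^-(F)$. Hence there are signs $s_+$ and $s_-$ such that
\begin{equation}\label{eq.type}
 \xi\in Z^\pm(F)\ \Longrightarrow\ y\in Z^{s_\pm}(\tilde F)\,.
\end{equation}
We call $(s_+,s_-)$ the type of the triple.

Suppose that $(f,y)$ is linked to two different points. We can prescribe a maximum or a minimum of $F$ at each of them independently. So all four signs of the two triples coincide. Therefore the type depends only on $(f,y)$, and if $s_+\neq s_-$, the point $\xi$ is unique.

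The linked triples of a given type form a closed set. Indeed, let such triples $(f_n,y_n,\xi_n)$ tend to $(f,y,\xi)$, and let $\xi\in Z^\pm(F)$. Choose diffeomorphisms $\psi_n\to1$ with $\psi_n(\xi_n)=\xi$. Apply~\eqref{eq.type} to $f_n$ and $F\circ\psi_n$, and pass to the limit.

Since $M$ is compact, the types divide the connected space $\cV\times N$ into finitely many disjoint closed sets. So there is only one type.

Suppose that $s_+=s_-$. Take a nonconstant function $F_0$. Let $\chi_1$ and $\chi_2$ be small nonconstant nondecreasing functions whose derivatives are supported in disjoint intervals inside the range of $F_0$. The functions $F_i=\chi_i\circ F_0$ have a common maximum and a common minimum, and $Z(F_1)\cup Z(F_2)=M$. Put $F=F_1+F_2$. Then
\begin{equation*}
 \osc\tilde F=\osc\tilde F_i+\osc(\tilde F-\tilde F_i)\,,
\end{equation*}
so $Z^\pm(\tilde F)\subset Z^\pm(\tilde F_i)$ by~\eqref{eq.sum}. Take $y\in Z^{-s_+}(\tilde F)$. It is linked to a point $\xi$, which lies in $Z(F_i)$ for some $i$. Then $y$ belongs to both $Z^{s_+}(\tilde F_i)$ and $Z^{-s_+}(\tilde F_i)$, which is impossible.

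Thus $s_+=-s_-$. Denote $s_+$ by $s$. Each $(f,y)$ is linked to a unique point $\rho_f(y)$. This map has a closed graph and a compact target, so it is continuous.

\emph{Step 3: formula~\eqref{eq.stone}.}
One inclusion is~\eqref{eq.type}. For the other, let $y\in Z^s(\tilde F)$ and suppose that $\xi=\rho_f(y)$ is not in $Z^+(F)$. Choose a small function $\chi$ with $0\leq\chi'<1$, constant on $(-\infty,F(\xi)]$ and nonconstant on the range of $F$. Put $F_1=\chi\circ F$. Then $\osc F=\osc F_1+\osc(F-F_1)$, so $y\in Z^s(\tilde F_1)$ as in Step~2. But $\xi\in Z^-(F_1)$, which gives $y\in Z^{-s}(\tilde F_1)$, a contradiction. The case of $Z^{-s}(\tilde F)$ is symmetric.

Taking $F$ with a single maximum at an arbitrary point, we also see that $\rho_f$ is surjective.

\emph{Step 4: irreducibility.}
Suppose that $\rho_f(N\setminus B)=M$ for a nonempty open set $B$. Shrinking $B$, we may assume that $\rho_f(\bar B)\neq M$. Let $\cO$ consist of the nonzero $F$ for which $Z^-(F)$ does not meet $\rho_f(\bar B)$. It satisfies the assumptions of Lemma~\ref{lem.test}; let $\cF$ be the corresponding compact set.

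By~\eqref{eq.stone}, for $F\in\cF$ the function $s\tilde F$ attains its maximum at some point outside $B$, and it does not attain its minimum on $\bar B$. Subtracting a sufficiently small bump function $\beta\geq0$ supported in $B$ changes neither extreme value, for all $F\in\cF$ at once. So $s\beta$ satisfies~\eqref{eq.test}, a contradiction.

\emph{Step 5: the derivative.}
Let the points $\xi=\rho_f(y)$ and $\xi'=\rho_f(y')$ be distinct. Choose $F$ with the only maximum at $\xi$ and the only minimum at $\xi'$. Then $s\bigl(\tilde F(y)-\tilde F(y')\bigr)=\osc F$. For $K_t=tK$ we obtain
\begin{equation*}
 s\bigl(\tilde K_t(y)-\tilde K_t(y')\bigr)\geq\osc F-\osc(F-tK)=t\bigl(K(\xi)-K(\xi')\bigr)+o(t)\,.
\end{equation*}
Exchanging $y$ and $y'$ gives the opposite inequality. If $\xi=\xi'$, compare both $y$ and $y'$ with a point of another fiber.
\end{proof}

We now remove the charts from the statement. For $f\in\cR$, put
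\begin{equation*}
 \sigma_f=\pi_f\circ\rho_f\circ\pi_{Tf}^{-1}\co N\to M\,,
\end{equation*}
and let $s_f$ be the sign $s$. For all $g\neq f$ near $f$, formula~\eqref{eq.stone} becomes
\begin{equation}\label{eq.poles}
 P^\pm(Tf,Tg)=\sigma_f^{-1}\bigl(P^{\pm s_f}(f,g)\bigr)\,.
\end{equation}
This determines $\sigma_f$ and $s_f$ independently of the charts. The map $\sigma_f$ is irreducible, and the sign $s_f$ is locally constant. By the proof of Lemma~\ref{lem.regular}, $\pi_{Tf}^{-1}$ is continuous in $f$ in the $C^0$ topology, so $\sigma_f(y)$ is continuous on $\cR\times N$.

For $z=(x,x^*)\in M\times M$, let $U_z=\{f\in U\mid f(x)=x^*\}$. If $f\in U_z$ is regular, put
\begin{equation*}
 \Theta(f,z)=\{(y,Tf(y))\mid\sigma_f(y)=x\}\subset N\times N\,.
\end{equation*}
The next lemma is the counterpart of Lemma~\ref{lem.A}.

\begin{lemma}\label{lem.locality}
For fixed $z$, the set $\Theta(f,z)$ is locally constant in $f\in\cR\cap U_z$.
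\end{lemma}
\begin{proof}
Let $f\in\cV\cap U_z$ and $\xi=\pi_f^{-1}(x)$. An element $g\in\cV$ belongs to $U_z$ if and only if $\xi$ is a critical point of $g-f$. Take $h=f+F\in\cV$, where $F$ has its only maximum at $\xi$ and this maximum is nondegenerate. For all $g\in U_z$ sufficiently near $f$, the function $h-g$ also has its only maximum at $\xi$. Applying~\eqref{eq.stone} at $g$ and at $h$, we get
\begin{equation*}
 \sigma_g^{-1}(x)=P^{s}(Tg,Th)=\sigma_h^{-1}(x)\,.
\end{equation*}
On this set $Tg=Th$. Hence $\Theta(g,z)=\Theta(h,z)$, which does not depend on $g$.
\end{proof}

\section{From the local correspondence to a diffeomorphism}\label{sec.global}

So far we have information only at regular elements, and the set $\cR$ could have many components. We first show that, for most $z$, the correspondence $\Theta$ extends across the complement of $\cR$.

The map $\ev\co U\times M\to M\times M$, $(f,x)\mapsto(x,f(x))$, is continuous and open. For each $n$, consider the pairs $(f,x)\in\cR\times M$ such that $\sigma_f^{-1}(x)$ has diameter less than $1/n$. They form an open subset of $U\times M$, which is dense by Lemma~\ref{lem.irr}(ii) of the appendix. By Lemma~\ref{lem.cat}, there is a residual set $\Omega\subset M\times M$ such that all these subsets are dense in the fiber of $\ev$ over each $z\in\Omega$. Together with Lemma~\ref{lem.locality}, this gives the following:
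\begin{equation}\label{eq.omega}
 \begin{gathered}
 \text{for $z\in\Omega$, the set $\cR\cap U_z$ is dense in $U_z$,}\\
 \text{and $\Theta(f,z)$ is a single point for every $f\in\cR\cap U_z$.}
 \end{gathered}
\end{equation}

\begin{proposition}\label{prop.incidence}
Let $z\in\Omega$, and let $C$ be a connected component of $U_z$. There is a point $w\in N\times N$ such that $\Theta(f,z)=\{w\}$ for all regular $f\in C$, and $w\in\gr Th$ for all $h\in C$.
\end{proposition}
\begin{proof}
By~\eqref{eq.omega}, it is enough to find such a point $w$ for a neighborhood in $U_z$ of an arbitrary $h\in U_z$.

Let $z=(x,x^*)$. Work in the flat chart centered at $h$, where $U_z$ consists of functions with a critical point at $x$. Take a small function $F$ whose only maximum is at $x$ and is nondegenerate. There are neighborhoods $\cO_0$ of $h$ and $\cO_1$ of $h+F$ in $U_z$ such that $P^+(f,g)=\{x\}$ for all $f\in\cO_0$ and $g\in\cO_1$. Choose a regular $g\in\cO_1$. Let $w=(y,Tg(y))$ be the point of $\Theta(g,z)$.

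Let $f\in\cO_0$. For small $\delta>0$, prolong the segment from $f$ to $g$ at both ends:
\begin{equation*}
 p=f-\delta(g-f)\,,\qquad r=g+\delta(g-f)\,.
\end{equation*}
Distances add along the sequence $p,f,g,r$, and hence along $Tp,Tf,Tg,Tr$. The pair $(Tg,Tr)$ is close, and $P^{s_g}(Tg,Tr)=\{y\}$ by~\eqref{eq.poles}. Lemma~\ref{lem.three} gives $Tf(y)=Tg(y)$. That is, $w\in\gr Tf$.

Suppose in addition that $f$ is regular. Then the pair $(Tp,Tf)$ is also close. By Lemma~\ref{lem.four}, $y\in P^{s_g}(Tp,Tf)$. By~\eqref{eq.poles}, this means that
\begin{equation}\label{eq.sign}
 \sigma_f(y)\in P^{s_fs_g}(f,g)\,.
\end{equation}
If $s_f=s_g$, then $\sigma_f(y)=x$, so $\Theta(f,z)=\{w\}$, as required.

Assume that $s_f\neq s_g$. Then $x'=\sigma_f(y)$ lies in $P^-(f,g)$, so $x'\neq x$. Change $g$ slightly within $\cO_1$ so that $g(x')\neq f(x')$. This changes neither $s_g$ nor, by Lemma~\ref{lem.locality}, the point $y$. So~\eqref{eq.sign} still holds, although $x'$ is no longer a pole. This contradiction completes the proof.
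\end{proof}

\begin{lemma}\label{lem.move}
Let $f,g\in U$, and let the points $z_1\in\gr f$ and $z_2\in\gr g$ differ in both coordinates. Then there is an $h$ that lies both in the component of $f$ in $U_{z_1}$ and in the component of $g$ in $U_{z_2}$.
\end{lemma}
\begin{proof}
A point can be moved along a given smooth path $c(t)$ by a Hamiltonian isotopy of arbitrarily small length, supported near the path. Indeed, at time $t$ take the function that is linear in normal coordinates at $c(t)$ and produces the velocity $\dot c(t)$ there. Cut it off in a ball of radius $\delta$. The resulting length is $O(\delta)$. The construction is continuous and uniform for compact families of paths, and it is trivial for a constant path.

Write $z_i=(x_i,x_i^*)$. Take a smooth path $g_t$ in $U$ from $f$ to $g$. The path $g_t(x_2)$ goes from $f(x_2)$ to $x_2^*$, and neither endpoint equals $x_1^*$. Since $\dim M\geq2$, it is homotopic, with fixed endpoints, to a path avoiding $x_1^*$. Let $k_t$ be a short isotopy that fixes $x_1^*$ and moves $f(x_2)$ along the new path. Put $h=k_1f$. As $U$ is $d$-open, the path $k_tf$ joins $f$ to $h$ in $U_{z_1}$.

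Let $\gamma_t$ be the path in $U$ that goes from $h$ back to $f$ and then to $g$. The loop $\gamma_t(x_2)$ at $x_2^*$ is contractible. Follow a smooth contraction by short isotopies, one for each $t$. This gives a continuous family $l_t\in G$ with $l_t\gamma_t(x_2)=x_2^*$, equal to $1$ at both ends. We can make $d(1,l_t)$ smaller than the distance from the compact path $\gamma$ to the complement of $U$. Then $l_t\gamma_t$ joins $h$ to $g$ in $U_{z_2}$.
\end{proof}

For $f\in\cR$ and $y\in N$, define two points of $\gr f$:
\begin{equation*}
 z_f(y)=\bigl(\sigma_f(y),\,f\sigma_f(y)\bigr)\,,\qquad z_f'(y)=z_f\bigl((Tf)^{-1}(y)\bigr)\,.
\end{equation*}
They correspond to the points of $\gr Tf$ whose first, respectively second, coordinate is $y$. Both are continuous in $(f,y)$.

\begin{proposition}\label{prop.product}
There are irreducible surjections $\sigma,\tau\co N\to M$ and a sign $\kappa$ such that
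\begin{equation}\label{eq.product}
 f^\kappa\circ\sigma=\tau\circ Tf\qquad\text{for all $f\in\cR$}\,.
\end{equation}
\end{proposition}
\begin{proof}
We claim that $z_f(y)$ and $z_g(y)$ have a common coordinate for all $f,g\in\cR$ and $y\in N$. Suppose that the open set $W$ of triples $(f,g,y)$ for which this fails is nonempty.

First, $W$ contains a triple with $Tf(y)\neq Tg(y)$. Otherwise there would be an $f\in\cR$ and a nonempty open $B\subset N$ such that $Tf_1=Tf$ on $B$ for all $f_1$ near $f$. By Lemma~\ref{lem.irr}(i), there is a nonempty open $O\subset M$ with $\sigma_f^{-1}(O)\subset B$. Let $f_1=f+F$, where $F\geq0$ is a small nonconstant bump function supported in $\pi_f^{-1}(O)$. All points outside $O$ are poles of $(f,f_1)$. By~\eqref{eq.poles}, all points outside $B$ are poles of $(Tf,Tf_1)$. Then $Tf_1=Tf$ everywhere, contradicting injectivity.

So the triples in $W$ with $Tf(y)\neq Tg(y)$ form a nonempty open set. The set $\ev^{-1}(\Omega)$ is residual in $U\times M$. By Lemma~\ref{lem.cat} applied to the projection onto $U$, for a residual set of $f$ we have $(x,f(x))\in\Omega$ for a residual set of $x$. For such regular $f$, Lemma~\ref{lem.irr}(iii) shows that $z_f(y)\in\Omega$ for a residual set of $y$. We can therefore choose the triple so that $z_1=z_f(y)$ and $z_2=z_g(y)$ both lie in $\Omega$.

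Let $h$ be given by Lemma~\ref{lem.move}. By Proposition~\ref{prop.incidence}, the graph of $Th$ contains both $(y,Tf(y))$ and $(y,Tg(y))$. This is impossible, and the claim is proved.

For fixed $y$, it follows that the set $\{z_f(y)\mid f\in\cR\}$ lies in a single slice $\{x\}\times M$ or $M\times\{x\}$. This set is not a point, because no point lies on the graphs of all elements of a nonempty open set. So exactly one of the two alternatives holds for each $y$. Each alternative is a closed condition on $y$, and $N$ is connected. Hence one of the two coordinates of the map $z_f$ does not depend on $f$. Denote it by $\sigma$. It equals $\sigma_f$ or $f\sigma_f$, so it is irreducible.

Repeat the argument with $z_f'$ and $(Tf)^{-1}$ in place of $z_f$ and $Tf$. The contradiction now comes from the injectivity of $Th$. We find that one coordinate of $z'_f$ does not depend on $f$; denote it by $\tau$.

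It is not the same coordinate as before. Otherwise $\sigma\circ(Tf)^{-1}$ would not depend on $f$, and by Lemma~\ref{lem.irr}(iv) neither would $Tf$. If $\sigma$ is the first coordinate, then $\tau=f\sigma(Tf)^{-1}$. If it is the second, then $\tau=f^{-1}\sigma(Tf)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Fix $f_0\in\cR$. For $f\in\cR$, equation~\eqref{eq.product} gives
\begin{equation}\label{eq.lift}
 \bigl(f_0^{-\kappa}f^\kappa\bigr)\circ\sigma=\sigma\circ\bigl((Tf_0)^{-1}\,Tf\bigr)\,.
\end{equation}
The elements $f_0^{-\kappa}f^\kappa$ fill a neighborhood of $1$, which generates $G$. Hence for every $g\in G$ there is a $g'\in G'$ with $g\sigma=\sigma g'$.

Since $G$ acts transitively on $M$, all fibers of $\sigma$ are homeomorphic. By Lemma~\ref{lem.irr}(ii), they are single points. Thus $\sigma$ is a homeomorphism, and $\sigma^{-1}G\sigma\subset G'$.

For $K\in C^\infty(M)$, the maps $\sigma^{-1}\exp(tK)\sigma$ form a continuous action of $\RR$ on $N$ by $C^\infty$ diffeomorphisms. By the Bochner--Montgomery theorem, such an action is smooth as a map $\RR\times N\to N$; see~\cite[Ch.~V]{MZ}. Take Hamiltonians $K_1,\dots,K_{2n}$ whose vector fields form a basis at a given point $x\in M$. The map
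\begin{equation*}
 (t_1,\dots,t_{2n})\mapsto\exp(t_1K_1)\cdots\exp(t_{2n}K_{2n})(x)
\end{equation*}
is a chart at $x$, and its composition with $\sigma^{-1}$ is smooth. So $\sigma^{-1}$ is smooth. It is equivariant for a transitive group of diffeomorphisms, so it has constant rank. Being bijective, it is a diffeomorphism.

The form $(\sigma^{-1})^*\eta$ is $G$-invariant. The stabilizer of a point in $G$ acts on the tangent space through the full symplectic group. It follows that $\eta=c\,\sigma^*\omega$ for a nonzero constant $c$. Conjugation by $\sigma$ multiplies Hamiltonians by $c$, and hence distances by $|c|$.

By~\eqref{eq.lift}, formula~\eqref{eq.main} holds on $\cR$ with $a=Tf_0\,\sigma^{-1}f_0^{-\kappa}\sigma\in G'$. Since $T$ preserves distances, $|c|=1$. Both sides of~\eqref{eq.main} are now $d$-continuous, and $\cR$ is dense in $U$. So the formula holds on all of $U$.
\end{proof}

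\begin{corollary}
Every isometry of $\Ham(M,\omega)$ onto itself that fixes the identity is an automorphism or an anti-automorphism of the group. These isometries form the group $\operatorname{Symp}^\pm(M,\omega)\times\mathbb Z_2$, where the first factor consists of the diffeomorphisms that preserve $\omega$ up to sign.
\end{corollary}
\begin{proof}
Only the uniqueness of $\sigma$ and $\kappa$ remains to be checked. The group $G$ is not commutative, so $\kappa$ is determined. A diffeomorphism commuting with all of $G$ is the identity, so $\sigma$ is determined.
\end{proof}

\begin{corollary}\label{cor.ball}
If some open Hofer ball in $\Ham(M,\omega)$ is isometric to an open Hofer ball in $\Ham(N,\eta)$, then $(M,\omega)$ is symplectomorphic to $(N,\eta)$ or to $(N,-\eta)$. \qed
\end{corollary}

\begin{corollary}
No nonempty $d$-open subset of $\Ham(M,\omega)$ is isometric to an open subset of a normed space.
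\end{corollary}
\begin{proof}
Otherwise a dilation would map a small ball onto the ball of half its radius, halving all distances. This would be an isometry onto a ball in $\Ham(M,2\omega)$, whose metric is $2d$. Corollary~\ref{cor.ball} excludes it, since $\omega$ and $2\omega$ have different total volumes.
\end{proof}

\begin{remark}
Theorem~\ref{thm.main} fails if $U$ and $U'$ are open only in the smooth topology. By (H2), the map of Example~\ref{ex.hj} gives an isometry between two such neighborhoods of $1\in G$. It fixes $1$ and has the identity as its derivative there. The only map of the form~\eqref{eq.main} with these properties is the identity. In the proof, $d$-openness enters through Lemma~\ref{lem.move}.
\end{remark}

\section*{Conclusions and discussion}

The nonlinear algebra--geometry duality takes different forms on different scales. Near a single function, the nonlinear homomorphisms are pullbacks by canonical relations, just as in the formal theory. On a whole algebra of functions only affine maps remain. On the group of Hamiltonian diffeomorphisms, the algebraic condition on the derivative can be replaced by a condition on distances. A map satisfying it on a Hofer ball is induced by a transformation of $M\times M$ that respects the two factors, up to their order.

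The only non-elementary symplectic input was (H1) and (H2). For isometries between whole groups, the proof applies to any bi-invariant metrics with these two properties. In the last step one then obtains $|c|=1$ by comparing the metrics along one-parameter subgroups, using (H2).

Several questions are left open. We have not treated noncompact manifolds, nor the metric completion of $\Ham(M,\omega)$, where generating functions no longer provide charts. It would also be natural to describe the isometries of the space of Lagrangian submanifolds Hamiltonian isotopic to a given one. For the zero section of a cotangent bundle, these would be the global versions of invertible thick morphisms. Section~\ref{sec.global} uses the product structure of $M\times M$, so that case needs another argument.

\appendix
\section{Irreducible maps and Baire category}

The following facts are standard. We include the proofs for completeness.

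\begin{lemma}\label{lem.irr}
Let $\sigma\co N\to M$ be an irreducible surjection of compact metric spaces.
\begin{enumerate}
\item[(i)] Every nonempty open $B\subset N$ contains $\sigma^{-1}(O)$ for some nonempty open $O\subset M$.
\item[(ii)] For each $n$, the points whose fiber has diameter less than $1/n$ form a dense open set. Hence the points with a one-point fiber form a residual set.
\item[(iii)] The preimage of a residual set is residual.
\item[(iv)] If $\psi_1$ and $\psi_2$ are homeomorphisms of $N$ with $\sigma\psi_1=\sigma\psi_2$, then $\psi_1=\psi_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take $O=M\setminus\sigma(N\setminus B)$. Note that $O\subset\sigma(B)$.

In (ii), openness follows from compactness. Given a nonempty open $O_0\subset M$, apply (i) to a ball in $\sigma^{-1}(O_0)$ of diameter less than $1/n$. This proves density.

A dense open subset of $M$ meets each $O$ from (i), so its preimage meets each $B$. This proves (iii).

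By (ii) and (iii), the points of $N$ that are alone in their fibers are dense. The homeomorphism $\psi_1\psi_2^{-1}$ fixes all of them, which proves (iv).
\end{proof}

The last lemma is a form of the Kuratowski--Ulam theorem.

\begin{lemma}\label{lem.cat}
Let $e\co X\to Y$ be a continuous open map, with $X$ second countable. Let $R\subset X$ be open and dense. Then $R\cap e^{-1}(z)$ is dense in $e^{-1}(z)$ for a residual set of $z\in Y$.
\end{lemma}
\begin{proof}
Let $O_j$ be a countable base of $X$. The set $e(O_j\cap R)$ is open and dense in the open set $e(O_j)$. So the difference $e(O_j)\setminus e(O_j\cap R)$ is nowhere dense. If $z$ lies in none of these differences, every $O_j$ that meets $e^{-1}(z)$ also meets $R\cap e^{-1}(z)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} A.~Banyaga. On isomorphic classical diffeomorphism groups. II. \emph{J. Differential Geom.}, 28:23--35, 1988.

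\bibitem{BP} M.~Bialy and L.~Polterovich. Geodesics of Hofer's metric on the group of Hamiltonian diffeomorphisms. \emph{Duke Math. J.}, 76:273--292, 1994.

\bibitem{Ca} F.~Cabello S\'anchez. Diameter preserving linear maps and isometries. \emph{Arch. Math.}, 73:373--379, 1999.

\bibitem{CDW} A.~S. Cattaneo, B.~Dherin, and A.~Weinstein. Symplectic microgeometry I: Micromorphisms. \emph{J. Symplectic Geom.}, 8:205--223, 2010.

\bibitem{Da} T.~Darvas. The isometries of the space of K\"ahler metrics. \emph{J. Eur. Math. Soc.}, 23:4091--4108, 2021.

\bibitem{Fi} R.~P. Filipkiewicz. Isomorphisms between diffeomorphism groups. \emph{Ergodic Theory Dynam. Systems}, 2:159--171, 1982.

\bibitem{GM} M.~Gy\H{o}ry and L.~Moln\'ar. Diameter preserving linear bijections of $C(X)$. \emph{Arch. Math.}, 71:301--310, 1998.

\bibitem{Ho} H.~Hofer. On the topological properties of symplectic maps. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 115:25--38, 1990.

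\bibitem{Hol} W.~Holszty\'nski. Continuous mappings induced by isometries of spaces of continuous functions. \emph{Studia Math.}, 26:133--136, 1966.

\bibitem{Kh} H.~M. Khudaverdian. Non-linear homomorphisms of algebras of functions are induced by thick morphisms. \texttt{arXiv:2006.03417}.

\bibitem{LM1} F.~Lalonde and D.~McDuff. The geometry of symplectic energy. \emph{Ann. of Math. (2)}, 141:349--371, 1995.

\bibitem{LM2} F.~Lalonde and D.~McDuff. Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows. I, II. \emph{Invent. Math.}, 122:1--33, 35--69, 1995.

\bibitem{LP} F.~Lalonde and L.~Polterovich. Symplectic diffeomorphisms as isometries of Hofer's norm. \emph{Topology}, 36:711--727, 1997.

\bibitem{Le} L.~Lempert. Isometries in spaces of K\"ahler potentials. \emph{Ann. Polon. Math.}, 123:423--458, 2019.

\bibitem{Ma} P.~Mankiewicz. On extension of isometries in normed linear spaces. \emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.}, 20:367--371, 1972.

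\bibitem{McD} D.~McDuff. Geometric variants of the Hofer norm. \emph{J. Symplectic Geom.}, 1:197--252, 2002.

\bibitem{MZ} D.~Montgomery and L.~Zippin. \emph{Topological transformation groups}. Interscience, New York, 1955.

\bibitem{Ro} H.~L. Royden. Automorphisms and isometries of Teichm\"uller space. In \emph{Advances in the theory of Riemann surfaces}, Ann. of Math. Studies 66, pages 369--383. Princeton Univ. Press, 1971.

\bibitem{V1} Th.~Th. Voronov. ``Nonlinear pullbacks'' of functions and $L_\infty$-morphisms for homotopy Poisson structures. \emph{J. Geom. Phys.}, 111:94--110, 2017.

\bibitem{V2} Th.~Th. Voronov. Microformal geometry and homotopy algebras. \emph{Proc. Steklov Inst. Math.}, 302:88--129, 2018. \texttt{arXiv:1411.6720}.

\end{thebibliography}

\end{document}
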